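# A Lefschetz theorem at infinity for strata of differentials and their orbit closures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Boissy proved that every connected component of a stratum of finite-area quadratic differentials has one end. Let $\mathcal M$ be such a component, or any $\mathrm{GL}_2^+(\mathbb R)$-orbit closure, of complex dimension $d$. We prove that, in the area-one locus, the inclusion of the set of surfaces with a saddle connection shorter than $\varepsilon$ is $(d-2)$-connected for every $\varepsilon>0$. We also prove that a finite cover of $\mathbb P\mathcal M$ has the homotopy type of a CW complex of dimension at most $d-1$. Both bounds are optimal for every component of every stratum of abelian differentials. Finally, for every $k$, each component of dimension at least two of a projectivized stratum of $k$-differentials has one end.

## 1. Introduction

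Let $\mathcal M$ be a connected component of a stratum of holomorphic abelian differentials, or of quadratic differentials with at most simple poles. More generally, $\mathcal M$ may be any $\mathrm{GL}_2^+(\mathbb R)$-orbit closure in such a stratum. Marked points are allowed, and an orbit closure with self-intersections is replaced by its normalization. Put
$$d=\dim_{\mathbb C}\mathcal M,\qquad \mathbb P\mathcal M=\mathcal M/\mathbb C^*,\qquad n=d-1 .$$
Let $\mathcal M_1$ be the area-one locus, and let $\mathcal M_{1,\varepsilon}\subset\mathcal M_1$ consist of the surfaces with a saddle connection of length less than $\varepsilon$.

A pair $(Y,T)$ is *$j$-connected* if, for $i\le j$, every map $(D^i,S^{i-1})\to(Y,T)$ is homotopic relative to $S^{i-1}$ to a map into $T$. Equivalently, $\pi_i(T)\to\pi_i(Y)$ is bijective for $i<j$ and surjective for $i=j$. This property is unchanged on passing to a cover of $Y$ and the full preimage of $T$. For orbifolds we test it on a manifold cover.

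### Previous results

* Boissy [B] proved that $\mathcal M_{1,\varepsilon}$ is connected when $\mathcal M$ is a component of a stratum. Hence $\mathcal M_1$ has one end.
* Dozier and Grushevsky, with an appendix by Lee [DG], reproved the abelian case. They extended one-endedness to components of projectivized strata of meromorphic 1-forms of dimension at least two, and raised the question of the higher homology of the boundary complex.
* Mondello [Mo] constructed, on projectivized abelian strata of genus $g$, an exhaustion function whose complex Hessian has at most $g$ nonpositive directions. By Morse theory this bounds the homotopy dimension by $n+g$. It also gives $(n-g-1)$-connectivity relative to suitable neighbourhoods of infinity.
* Chen [C1, C2] proved that hyperelliptic components, certain low-genus strata and orbit closures, and all strata of infinite area are affine after projectivization. Their homology therefore vanishes above the complex dimension.

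Whether all projectivized strata and orbit closures are affine is asked in [C1]. Even the existence of complete curves in projectivized holomorphic strata is open in general [Mu].

### New results

We remove the loss of $g$ in the topological bounds, for all strata and all orbit closures.

**Theorem A.** *Let $\mathcal M$ be as above.*

1. *For every $\varepsilon>0$, the pair $(\mathcal M_1,\mathcal M_{1,\varepsilon})$ is $(d-2)$-connected.*
2. *The orbifold $\mathbb P\mathcal M$ has a finite manifold cover with the homotopy type of a CW complex of dimension at most $d-1$. In particular, $H_i(\mathbb P\mathcal M;\mathbb Q)=0$ for $i>\dim_{\mathbb C}\mathbb P\mathcal M$.*
3. *Suppose that $\mathcal M$ is a component of a stratum of abelian differentials. Then both bounds are optimal: the pair in (1) is not $(d-1)$-connected for small $\varepsilon$, and the cover in (2) is not homotopy equivalent to a complex of dimension less than $d-1$.*

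For example, for $\mathcal H(2g-2)$ the connectivity improves from $g-2$ to $2g-2$. The bound on the homotopy dimension improves from $3g-1$ to $2g-1$.

**Corollary B.**

1. *If $d\ge3$, that is, if $\mathbb P\mathcal M$ is not a Teichmüller curve, then $\mathcal M_1$ and all its connected finite covers have exactly one end. The preimage of $\mathcal M_{1,\varepsilon}$ is connected even in the universal cover.*
2. *If $d\geq4$, then $\pi_1^{\rm orb}(\mathcal M_{1,\varepsilon})\to\pi_1^{\rm orb}(\mathcal M_1)$ is an isomorphism for every $\varepsilon$. This includes all abelian strata of genus at least two.*
3. *For a component of a holomorphic abelian stratum, the boundary complex of the multi-scale compactification has reduced rational homology only in its top degree $n-1$.*

The exception in (1) is necessary, since a Teichmüller curve can have several cusps.

We also extend the theorems of [B] and [DG] to differentials of every order. Let $k\geq 1$, and let $\mu=(\mu_1,\dots,\mu_m)$ be integers with sum $k(2g-2)$, where $2g-2+m>0$. Let $\mathcal P^k_g(\mu)\subset\mathcal M_{g,m}$ be the closed locus where $\sum\mu_ip_i$ is a $k$-canonical divisor.

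**Theorem C.** *Every connected component of $\mathcal P^k_g(\mu)$ of complex dimension at least two has exactly one end.*

### Method

We apply Morse theory to $\log(\mathrm{area}/\mathrm{systole}^2)$. Systole functions have long been used as Morse functions; see [Ak], and see [BG] for local maxima of the flat systole. The use of area and inverse lengths to build exhaustion functions, and the auxiliary function in Lemma 2, come from [Mo].

The new step is an estimate of the *real* Hessian at critical points. The deformations that fix the periods of a set of saddle connections form a complex subspace defined over $\mathbb R$. On such a subspace the area form has equally many positive and negative directions. Each positive complex direction contributes two positive real directions, and this compensates exactly for the negative ones. We do not prove that strata are affine or Stein.

## 2. Preliminaries

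### Linear manifolds

A translation surface is a triple $(C,\omega,\Sigma)$, where $\Sigma$ is a nonempty finite set containing the zeros of the holomorphic form $\omega$. Let $H$ be a stratum of these, with the points of $\Sigma$ labelled and with a level-3 structure on $C$. Then $H$ is a complex manifold on which $\mathbb C^*$ acts freely and properly.

Period coordinates identify $H$ locally with an open subset of $H^1(C,\Sigma;\mathbb C)$. The area is $A(x)=h(x,x)$, where
$$h(v,w)=\frac i2\int_C v\wedge\bar w$$
is computed on the images of $v,w$ in absolute cohomology. This Hermitian form is constant in period coordinates and may be degenerate. A saddle connection $\gamma$, with either orientation, defines a complex linear functional $z_\gamma(v)=\int_\gamma v$. Its length on $x$ is $|z_\gamma(x)|$. We have
$$h(\bar v,\bar v)=-h(v,v),\qquad z_\gamma(\bar v)=\overline{z_\gamma(v)}. \tag{1}$$

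A *linear manifold* is a connected complex manifold $M$ with a $\mathbb C^*$-action and a proper equivariant holomorphic immersion $M\to H$, such that period coordinates identify $M$ locally with an open subset of a complex linear subspace $V$. We call $M$ *real* if $V=\bar V$. Define
$$b=\begin{cases}0&\text{if $M$ is real,}\\ \text{the largest complex dimension of an $h$-negative definite subspace of }V&\text{otherwise.}\end{cases}$$

There are two standard sources of linear manifolds.

* Consider a component of a stratum of primitive $k$-differentials of finite area. Pass to the canonical cyclic cover $\hat C$, and mark the full preimage $\hat\Sigma$ of the singularities and marked points. Adding labels and a level structure gives a linear manifold. Here $V$ is the eigenspace of the deck group in $H^1(\hat C,\hat\Sigma;\mathbb C)$ containing the $k$-th root of the differential [BCGGM1]. It is real for $k\le2$. Lengths of saddle connections are unchanged, and the area is multiplied by $k$.
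* By Eskin–Mirzakhani–Mohammadi [EMM], orbit closures are properly immersed suborbifolds, locally defined by real homogeneous linear equations in period coordinates.

Thus every $\mathcal M$ in Theorem A has a finite cover that is a real linear manifold.

Fix a linear manifold $M$ of dimension $d$. Then $X=M/\mathbb C^*$ is a complex manifold of dimension $n=d-1$. Let $\operatorname{sys}$ be the length of a shortest saddle connection, and put
$$\rho_\gamma=-\log|z_\gamma|^2,\qquad \rho=\max_\gamma\rho_\gamma=-\log \operatorname{sys}^2,\qquad f=\log A+\rho .$$
The function $f$ descends to $X$. Its sublevel sets are compact by the standard compactness criterion for strata [KMS]. We write
$$X_\varepsilon=\{f>-2\log\varepsilon\}.$$

### Short saddle connections

A translation surface has finitely many saddle connections below any given length, and each persists under small deformations. Deforming a triangulation of $x$ gives $L$-bilipschitz maps from $x$ to nearby surfaces $y$, preserving $\Sigma$, with $L\to1$ as $y\to x$.

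**Lemma 1.** *Let $\Gamma$ be the finite set of saddle connections of $x\in H$ of length less than $2\operatorname{sys}(x)$. For $y$ near $x$, every saddle connection of $y$ of length at most $\frac32\operatorname{sys}(y)$ is the continuation of an element of $\Gamma$.*

*Proof.* Take $y$ so close to $x$ that $\Gamma$ persists, $L\le1.1$, and $\operatorname{sys}(y)\le1.1\operatorname{sys}(x)$. The metric completion of the universal cover of $C\setminus\Sigma$ is CAT(0). The unique geodesic between two of its completion points is a concatenation of saddle connections.

Lift the given saddle connection of $y$ to this space. The points corresponding to its endpoints for $x$ are distinct, and their distance is at most $\frac32(1.1)^2\operatorname{sys}(x)<2\operatorname{sys}(x)$. They are therefore joined by a single saddle connection, which belongs to $\Gamma$. By uniqueness of geodesics, its continuation to $y$ is the given one. ∎

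In particular, $\operatorname{sys}$ is continuous. Moreover, if $y_j\to x$ and $\eta_j\to0$, then for large $j$,
$$\rho_\gamma(y_j)\ge\rho(y_j)-\eta_j\quad\Longrightarrow\quad \gamma\text{ continues a shortest saddle connection of }x. \tag{2}$$

### An auxiliary function

We write $D^2$ for the real Hessian in period coordinates, regarded as a quadratic form. The following function will handle the directions in which $h$ degenerates.

**Lemma 2.** *There is a smooth $\mathbb C^*$-invariant function $u$ on $M$ with the following property. Suppose that $A(x)=1$, and that $K\subset V$ is a complex subspace with $h(K,K)=0$ and $h(K,x)=0$. Then $D^2u_x$ is positive definite on a real subspace of $K$ of real dimension $\dim_{\mathbb C}K$.*

*Proof.* We first construct a strictly plurisubharmonic function on $H$, following [Mo].

Let $e=\dim_{\mathbb C}H$. For $1\le i\le e$, let $\lambda_i(x)$ be the least $\ell$ such that the paths of length at most $\ell$ with endpoints in $\Sigma$ span a subspace of $H_1(C,\Sigma;\mathbb R)$ of dimension at least $i$. The bilipschitz comparison shows that $\lambda_i$ is continuous. Put $\psi=\sum_i\lambda_i^{-2}$.

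Every such path is homologous to a sum of saddle connections of no greater total length. So, choosing greedily, we find a homology basis of saddle connections $\gamma_1,\dots,\gamma_e$ on $x$ with lengths $\lambda_1(x),\dots,\lambda_e(x)$. For $y$ near $x$, the $i$-th shortest of their continuations has length at least $\lambda_i(y)$. Hence
$$\psi(y)\ge\sum_i|z_{\gamma_i}(y)|^{-2},$$
with equality at $y=x$. The Levi form of the right side at $x$ is
$$v\longmapsto\sum_i\frac{|z_{\gamma_i}(v)|^2}{|z_{\gamma_i}(x)|^{4}}.$$

Let $x$ range over a small period chart, with a fixed Hermitian norm $|\cdot|$. The lengths of the $\gamma_i$ are then bounded, and their classes range over a finite set. So these Levi forms are at least $2c|v|^2$ for a uniform $c>0$. It follows that the continuous function $\psi-c|\cdot|^2$ satisfies the sub-mean inequality on all sufficiently small complex discs centred at any given point. Thus $\psi$ is strictly plurisubharmonic.

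Richberg's theorem [De, Theorem I.5.21] says that a continuous strictly plurisubharmonic function on a complex manifold can be approximated by smooth strictly plurisubharmonic functions. Choose one such approximation, average it over $S^1$, and pull it back to $M$. Call the result $\Psi$, and set
$$u(x)=\Psi\bigl(x/\sqrt{A(x)}\bigr).$$

For $x$ and $K$ as in the statement, $A=1$ on $x+K$, so $u=\Psi$ on $x+K$ near $x$. Therefore $D^2u_x(v)+D^2u_x(iv)>0$ for nonzero $v\in K$. A real subspace of $K$ on which $D^2u_x\le0$ thus contains no complex line, and so has real dimension at most $\dim_{\mathbb C}K$. Diagonalizing $D^2u_x|_K$ finishes the proof. ∎

## 3. The Hessian estimate

### Smoothing the systole

Choose a smooth nondecreasing function $\beta$ that vanishes on $(-\infty,-1]$ and is positive elsewhere. Let $\chi(t)$ be the constant multiple of $\int_{-\infty}^te^\tau\beta(\tau)\,d\tau$ with $\chi(0)=1$. Then $\chi$ vanishes on $(-\infty,-1]$, and
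$$\chi''\ge\chi'>0\quad\text{on }(-1,\infty).$$

For $0<\eta\le\frac12$, define $R=R_\eta$ on $M$ by
$$\sum_\gamma\chi\!\left(\frac{\rho_\gamma-R}{\eta}\right)=1, \tag{3}$$
where the sum is over all unoriented saddle connections. As a function of $R$, the left side is continuous, and it is strictly decreasing where positive. It is at least $1$ at $R=\rho$ and vanishes at $R=\rho+\eta$. So there is a unique solution, and
$$\rho\le R\le\rho+\eta,\qquad R(tx)=R(x)-\log|t|^2\quad(t\in\mathbb C^*).$$

Only saddle connections with $\rho_\gamma>\rho-\eta$ contribute to (3). Since $e^{1/4}<\frac32$, Lemma 1 allows us to restrict the sum locally to a fixed finite set $\Gamma$. By the implicit function theorem, $R$ is smooth.

Put $t_\gamma=(\rho_\gamma-R)/\eta$ and $w_\gamma=\chi'(t_\gamma)/\sum_\alpha\chi'(t_\alpha)$. These weights are nonnegative and sum to $1$. Differentiating (3) twice and using $\chi''\ge\chi'$ gives
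$$dR=\sum_\gamma w_\gamma\,d\rho_\gamma,\qquad 
D^2R\ \ge\ \sum_\gamma w_\gamma D^2\rho_\gamma+\frac1\eta\sum_\gamma w_\gamma\,(d\rho_\gamma-dR)^2. \tag{4}$$
We also record that
$$(d\rho_\gamma)_x(v)=-2\operatorname{Re}\frac{z_\gamma(v)}{z_\gamma(x)},\qquad (D^2\rho_\gamma)_x(v)=2\operatorname{Re}\frac{z_\gamma(v)^2}{z_\gamma(x)^2}. \tag{5}$$

For $0<\delta\le\frac12$, define
$$F_\delta=\log A+R_{\delta^4}+\delta u .$$
This is a smooth function on $X$. As $\delta\to0$, it converges to $f$ uniformly on compact sets.

**Proposition 3.** *Let $Z\subset X$ be compact. For all sufficiently small $\delta$, the Hessian of $F_\delta$ has at least $n-b$ positive eigenvalues at each critical point in $Z$.*

*Proof.* Suppose not. Then there are $\delta_j\to0$ and critical points of $F_{\delta_j}$ in $Z$ at which the conclusion fails. Lift them to area-one points $x_j\in M$. After passing to a subsequence, $x_j\to x$. We work in a period chart at $x$, with linear model $V$ and a fixed norm.

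At a critical point, the Hessian on $M$ is the pullback of the Hessian on $X$. It therefore suffices to find, for large $j$, a real subspace of $V$ of dimension at least $n-b$ on which $D^2F_{\delta_j}$ is positive definite at $x_j$.

Write $\delta=\delta_j$. Weights and derivatives are evaluated at $x_j$ unless stated otherwise. All constants $c_i,C_i>0$ and all implied constants are independent of $j$. By (4),
$$D^2F_\delta\ge B_j+S_j,$$
where
$$B_j=D^2\log A+\sum_\gamma w_\gamma D^2\rho_\gamma+\delta D^2u,\qquad S_j=\delta^{-4}\sum_\gamma w_\gamma(d\rho_\gamma-dR)^2 .$$
The quadratic forms $B_j$ are uniformly bounded.

Pass to a further subsequence along which the nonempty set
$$\Gamma'=\{\gamma\in\Gamma: w_\gamma\ge\delta^2\}$$
is independent of $j$. Put
$$W=\{v\in V: z_\gamma(v)=0\text{ for all }\gamma\in\Gamma'\},\qquad r=\dim_{\mathbb C}V/W\ge1 .$$
Choose an $h$-orthogonal decomposition into complex subspaces
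$$W=W_+\oplus W_-\oplus K,$$
where $h$ is positive definite on $W_+$, negative definite on $W_-$, and $K$ is the radical of $h|_W$.

*Step 1: positive directions in $W$.* By (5), both $d\rho_\gamma$ and $D^2\rho_\gamma$ vanish on $W$ for $\gamma\in\Gamma'$. All other weights are less than $\delta^2$. Hence
$$dR|_W=O(\delta^2),\qquad \sum_\gamma w_\gamma D^2\rho_\gamma|_W=O(\delta^2).$$
The equation $dF_\delta=0$ now gives
$$d\log A|_W=O(\delta). \tag{6}$$
In the limit, $\operatorname{Re}h(v,x)=0$ for all $v\in W$. Since $W$ is complex, $h(W,x)=0$. By Lemma 2, there is a real subspace $K_+\subset K$ of real dimension $\dim_{\mathbb C}K$ on which $D^2u_x$ is positive definite.

Since $A(x_j)=1$, we have $D^2\log A(v)=2h(v,v)-(d\log A(v))^2$. Together with (6), this gives
$$B_j(v)=2h(v,v)+\delta D^2u(v)+O(\delta^2)|v|^2\qquad(v\in W).$$
Let $v=v_++v_0\in W_+\oplus K_+$. For large $j$,
$$h(v,v)=h(v_+,v_+)\ge c_1|v_+|^2,\qquad D^2u(v)\ge c_1|v_0|^2-C_1|v_+|^2 .$$
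Therefore, for large $j$,
$$B_j(v)\ge c_2\,\delta\,|v|^2\qquad(v\in W_+\oplus K_+). \tag{7}$$

*Step 2: positive directions transverse to $W$.* Choose $\gamma_1,\dots,\gamma_r\in\Gamma'$ whose periods form a basis of $(V/W)^*$. Choose $e_2,\dots,e_r\in V$ such that
$$z_{\gamma_a}(e_a)=z_{\gamma_a}(x),\qquad z_{\gamma_l}(e_a)=0\quad(1\le l\le r,\ l\ne a).$$
Their real span $N$ has dimension $r-1$ and meets $W$ trivially.

Consider the functionals $\ell_a=d\rho_{\gamma_a}-d\rho_{\gamma_1}$ for $2\le a\le r$. They vanish on $W$ at every $x_j$. At $x$, formula (5) gives $\ell_a(\sum_l y_le_l)=-2y_a$ for real $y_l$. So for large $j$,
$$\sum_a\ell_a(v+y)^2\ge c_3|y|^2\qquad(v\in W,\ y\in N).$$
For each $a$, keeping only the terms of $S_j$ indexed by $\gamma_a$ and $\gamma_1$ shows that $S_j\ge\frac12\delta^{-2}\ell_a^2$. Consequently
$$S_j(v+y)\ge c_4\,\delta^{-2}|y|^2\qquad(v\in W,\ y\in N). \tag{8}$$
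If $r=1$, then $N=0$ and (8) is trivial.

*Step 3: counting.* For $v\in W_+\oplus K_+$ and $y\in N$, the estimates (7) and (8) and the boundedness of $B_j$ give
$$D^2F_\delta(v+y)\ge c_2\delta|v|^2-C_2|v||y|+(c_4\delta^{-2}-C_2)|y|^2 .$$
The right side is positive definite for large $j$, because the product of its diagonal coefficients tends to infinity. So $D^2F_\delta$ is positive definite on $W_+\oplus K_+\oplus N$. This space has real dimension
$$2\dim_{\mathbb C}W_++\dim_{\mathbb C}K+r-1=n+\dim_{\mathbb C}W_+-\dim_{\mathbb C}W_- .$$

If $M$ is real, then (1) shows that complex conjugation preserves $W$ and exchanges its positive and negative definite subspaces. Hence $\dim W_+=\dim W_-$, and the dimension above is $n$. If $M$ is not real, then $\dim_{\mathbb C} W_-\le b$ by definition. In both cases we have a contradiction. ∎

## 4. A global Morse function

**Proposition 4.** *For every $\sigma>0$ there is a Morse function $F$ on $X$ with $|F-f|<\sigma$, all of whose critical points have index at most $n+b$.*

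*Proof.* We patch the functions $F_\delta$ together in regions where they have no critical points.

The functions $f_\gamma=\log A+\rho_\gamma$ are smooth and locally defined on $X$. Call $x\in X$ *singular* if $0$ lies in the convex hull of the $df_\gamma(x)$, where $\gamma$ ranges over the shortest saddle connections of $x$. By (2), the singular set is closed. Since $f$ is proper, its image under $f$ is also closed. We call this image the set of singular values.

The singular values have measure zero. Indeed, at a singular point $x$, Carathéodory's theorem gives shortest saddle connections $\gamma_0,\dots,\gamma_l$ such that the $df_{\gamma_i}(x)$ are affinely independent and contain $0$ in their convex hull. The equations $f_{\gamma_0}=\dots=f_{\gamma_l}$ define a submanifold on the open set where these differentials are affinely independent. The restriction of $f_{\gamma_0}$ to this submanifold has a critical point at $x$, with value $f(x)$. Countably many charts and tuples suffice, so Sard's theorem applies.

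We can therefore choose $p_1<q_1<p_2<q_2<\cdots$, tending to infinity, such that no interval $[p_j,q_j]$ contains a singular value. With $q_0=-\infty$, define compact sets
$$Z_j=\{q_{j-1}\le f\le p_j\},\qquad E_j=\{p_j\le f\le q_j\}.$$
Choose smooth functions $\theta_j:X\to[0,1]$ equal to $0$ near $\{f\le p_j\}$ and to $1$ near $\{f\ge q_j\}$.

We claim that there is $\tau_j>0$ such that
$$G=(1-\theta_j)F_\delta+\theta_jF_{\delta'}$$
has no critical point in $E_j$ whenever $\delta,\delta'<\tau_j$. We have
$$dG=(1-\theta_j)\,dF_\delta+\theta_j\,dF_{\delta'}+(F_{\delta'}-F_\delta)\,d\theta_j .$$
By (4), on $E_j$ this differs by $O(\delta+\delta')$ from a convex combination of differentials $df_\gamma$ with $\rho_\gamma\ge\rho-\max(\delta,\delta')^4$. If the claim failed, there would be a convergent sequence of critical points in $E_j$ with $\delta,\delta'\to0$. By (2), its limit would be singular, contrary to the choice of $[p_j,q_j]$.

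Put $\tau_0=\frac12$. Choose $\delta_j<\min(\tau_{j-1},\tau_j)$ so small that Proposition 3 holds on $Z_j$ and $|F_{\delta_j}-f|<\sigma$ on $\{f\le q_j\}$. Define
$$F^0=F_{\delta_j}\ \text{ on }Z_j,\qquad F^0=(1-\theta_j)F_{\delta_j}+\theta_jF_{\delta_{j+1}}\ \text{ on }E_j .$$
This function is smooth and satisfies $|F^0-f|<\sigma$. At each point, either $dF^0\ne0$ or the Hessian has at least $n-b$ positive eigenvalues.

These are open conditions on 2-jets, so they hold in a neighbourhood of $F^0$ in the strong $C^2$ topology. Smooth Morse functions are dense in that topology [Hi, Chapter 6]. Any Morse function $F$ in this neighbourhood has all indices at most $2n-(n-b)=n+b$. ∎

**Theorem 5.** *For every linear manifold $M$, the manifold $X$ has the homotopy type of a CW complex of dimension at most $n+b$. For every $\varepsilon>0$, the pair $(X,X_\varepsilon)$ is $(n-b-1)$-connected.*

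*Proof.* The functions in Proposition 4 have compact sublevel sets. So $X$ has the homotopy type of a CW complex with one cell for each critical point, of dimension equal to its index [Mi, Theorem 3.5].

For the second assertion, put $c=-2\log\varepsilon$. Let $\varphi:(D^i,S^{i-1})\to(X,X_\varepsilon)$ be a map with $i<n-b$. Choose $\sigma>0$ such that $f>c+3\sigma$ on $\varphi(S^{i-1})$. Take $F$ from Proposition 4, and a regular value $a\in(c+\sigma,c+2\sigma)$. Then
$$\varphi(S^{i-1})\subset\{F\ge a\}\subset X_\varepsilon .$$
Apply Morse theory to $-F$ on the compact manifold with boundary $\{F\le a\}$. It shows that $X$ is obtained from $\{F\ge a\}$ by attaching finitely many handles of index at least $n-b>i$. By cellular approximation, $\varphi$ is homotopic relative to $S^{i-1}$ to a map into $\{F\ge a\}$. ∎

## 5. Proofs of Theorem A and Corollary B

### Theorem A, parts (1) and (2)

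Choose a real linear manifold $M$ that finitely covers $\mathcal M$, and apply Theorem 5 with $b=0$.

The area-one locus $M_1$ is a circle bundle over $X$, and $M_{1,\varepsilon}$ is the full preimage of $X_\varepsilon$. Hence $(M_1,M_{1,\varepsilon})$ is also $(n-1)$-connected. For quadratic differentials, passing to the double cover only rescales $\varepsilon$. This proves (1).

The manifold $X$ is the cover required in (2). The assertion about rational homology follows by transfer. ∎

### Theorem A, part (3)

We may label the $m$ points of $\Sigma$. We use the following facts about the multi-scale compactification of $\mathbb P\mathcal M$ [BCGGM2].

* It is a compact complex orbifold with normal crossing boundary.
* A boundary point consists of a stable pointed curve, a level structure on its dual graph, nonzero meromorphic differentials $\omega_v$ on its components, and a finite amount of further data (prong-matchings). The differentials are taken up to rescaling each level. Along an open boundary stratum their orders are fixed, and their only other constraints are linear conditions on residues at poles.
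* The local boundary branches correspond to the horizontal edges and to the passages between consecutive levels. Let $T_e$ be the Dehn twist associated with an edge $e$. The monodromy for a horizontal edge $e$ is $T_e$. The monodromy for the $i$-th passage is $\prod_eT_e^{l_i/\kappa_e}$, taken over the edges crossing that passage. Here $\kappa_e\geq 1$ is the number of prongs, and $l_i$ is a positive common multiple of these $\kappa_e$.

*There is a zero-dimensional boundary stratum.* The boundary is nonempty because $\mathbb P\mathcal M$ is noncompact. Let $B$ be a connected open boundary stratum of minimal dimension. Then $B$ is closed, hence compact.

Suppose that some $\omega_v$ is holomorphic. No residue condition involves it, so we can apply the Teichmüller flow to $\omega_v$ alone, in a direction that contracts a saddle connection. This gives a path in $B$ along which the corresponding pointed component degenerates, contradicting compactness. Thus every $\omega_v$ has a pole.

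Projectivized strata of 1-forms with a pole are affine [C2, Theorem 1.2]. So on a connected finite cover of $B$ on which components and nodes are labelled, each pointed component is constant, and so is its differential up to scale. Suitable powers of the ratios of scales within a level are then holomorphic functions on this compact cover. They too are constant. Hence $\dim B=0$.

*The monodromies at $B$ are independent.* There are $n$ boundary branches at $B$. An orbifold chart there gives a map from the torus $\mathbb T^n$ to $\mathbb P\mathcal M$, whose coordinate circles have the monodromies listed above.

The twists $T_e$ are independent commuting elements of $\mathrm{Mod}_{g,m}$. So in a relation among the $n$ monodromies, those of the horizontal edges have exponent zero. If $a_i$ is the exponent for the $i$-th passage, then
$$\sum_{i\text{ crossed by }e}a_il_i=0\qquad\text{for every edge }e .$$
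Assign to each vertex the sum of the $a_il_i$ over the passages above it. This function takes equal values at the two ends of every edge. The graph is connected and every level is occupied, so all $a_i$ vanish.

*Conclusion.* A finite cover of the torus therefore gives a $\pi_1$-injective map $\mathbb T^n\to X$. Let $\Lambda\cong\mathbb Z^n$ be the image in $\pi_1X$, and let $X_\Lambda$ be the corresponding cover. The composite $\mathbb T^n\to X_\Lambda\to K(\Lambda,1)$ is a homotopy equivalence. So for the local system $\mathcal L=\mathbb Q[\pi_1X/\Lambda]$,
$$H_n(X;\mathcal L)=H_n(X_\Lambda;\mathbb Q)\ne0 .$$
Thus $X$ is not homotopy equivalent to a complex of dimension less than $n$. By Poincaré duality,
$$0\ne H^n_c(X;\mathcal L)=\varinjlim_{\varepsilon\to0}H^n(X,X_\varepsilon;\mathcal L).$$
Hence $(X,X_\varepsilon)$ is not $n$-connected for any sufficiently small $\varepsilon$, and neither is $(M_1,M_{1,\varepsilon})$. ∎

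### Corollary B

If $d\ge3$, the pair in Theorem A(1) is 1-connected. So the preimage of $\mathcal M_{1,\varepsilon}$ in every connected cover is nonempty and connected. In a finite cover, the complements of these preimages are compact, and every compact set lies in one of them. This proves (1).

If $d\ge4$, the pair is 2-connected, which gives (2).

For (3), let $\Delta$ be the boundary complex, which has dimension $n-1$. For a smooth $n$-dimensional Deligne–Mumford stack $Y$ with a normal crossing compactification, [CGP, Theorem 5.8] gives
$$\tilde H_i(\Delta;\mathbb Q)\cong\operatorname{Gr}^W_{2n}H^{2n-1-i}(Y;\mathbb Q).$$
For $Y=\mathbb P\mathcal M$, the right side vanishes when $i<n-1$, by Theorem A(2). ∎

## 6. Proof of Theorem C

Let $Y$ be a connected finite manifold cover of the given component, and let $n=\dim_{\mathbb C} Y\ge2$. It suffices to show that $Y$ has one end. We use two standard facts.

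**(a)** If $H^0_c(Y;\mathbb Q)=H^1_c(Y;\mathbb Q)=0$, then $Y$ has exactly one end. This follows from the exact sequence
$$H^0_c(Y)\to H^0(Y)\to\varinjlim_{Z\text{ compact}} H^0(Y\setminus Z)\to H^1_c(Y).$$

**(b)** If $S$ is an affine local complete intersection of pure dimension $e$, then $H^i_c(S;\mathbb Q)=0$ for $i<e$. This is Artin vanishing for the perverse sheaf $\mathbb Q_S[e]$; see [Di, §§5.1–5.2].

**Infinite area, or genus at most one.** If some $\mu_i\le-k$, then $Y$ is affine by [C2, Theorem 1.2]. If $g\le1$, then $Y$ is affine because $\mathcal M_{0,m}$ and $\mathcal M_{1,m}$ have affine coarse spaces. In both cases (a) and (b) apply.

From now on the area is finite and $g\ge2$. A component consisting of proper powers is identified with a component of a stratum of lower order, so we may assume that the differentials are primitive. Corollary B handles $k\le2$. We therefore assume $k\ge3$. In this case $n=2g-3+m$ [BCGGM1, Theorem 1.1].

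**Genus at least three.** Take $Y=X$, where $M$ is the linear manifold of canonical covers $(\hat C,\omega,\hat\Sigma)$.

The holomorphic 1-forms on $\hat C$ in the eigenspace of $\omega$ are the forms $\phi\,\omega$, where $\phi$ is a meromorphic function on $C$, holomorphic away from the $p_i$, with $\operatorname{ord}_{p_i}\phi+\mu_i/k>-1$. They give an $h$-positive definite subspace of $V$ of dimension $h^0(C,D)$, where
$$D=\sum_i\lceil\mu_i/k\rceil\,p_i .$$

If some $\mu_i$ is not divisible by $k$, then $\deg D\ge2g-1$. Riemann–Roch gives $h^0(C,D)\ge g$.

Otherwise $\deg D=2g-2$, so $h^0(C,D)\ge g-1$. In this case the deck group acts freely on $\hat\Sigma$. So $V$ contains a nonzero vector in the kernel of $H^1(\hat C,\hat\Sigma)\to H^1(\hat C)$, and this vector lies in the radical of $h$.

In both cases $h$ is positive semidefinite on a subspace of $V$ of dimension $g$. Thus $b\le d-g$, and
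$$n-b-1\ge g-2\ge1 .$$
By Theorem 5, every $X_\varepsilon$ is nonempty and connected. So $X$ has one end.

**Genus two.** First suppose $m=1$. On a fixed curve $C$, the equation $2k\,p\sim kK_C$ has finitely many solutions, since the Abel–Jacobi map is injective and the Jacobian has finitely many $2k$-torsion points. The proper map from $Y$ to the moduli space of genus-two curves is therefore finite. That moduli space is affine, so $Y$ is affine, and (a) and (b) apply.

Now suppose $m\ge2$, so that $n\ge3$. Let $Y'\subset Y$ be the locus where $p_1$ is a Weierstrass point. In the coarse space of $\mathcal M_{2,1}$, the Weierstrass divisor and its complement are finite quotients of $\mathcal M_{0,6}$ and $\mathcal M_{0,7}$ respectively, so both are affine. The forgetful map $\mathcal M_{2,m}\to\mathcal M_{2,1}$ is affine. Hence $Y'$ and $Y\setminus Y'$ are affine.

The locus $Y'$ is empty, all of $Y$, or a hypersurface in the smooth variety $Y$, of dimension $n-1\geq2$. By (b), both outer terms of the exact sequence
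$$H^i_c(Y\setminus Y';\mathbb Q)\to H^i_c(Y;\mathbb Q)\to H^i_c(Y';\mathbb Q)$$
vanish for $i\le1$. By (a), $Y$ has one end. ∎

## References

[Ak] H. Akrout, *Singularités topologiques des systoles généralisées*, Topology 42 (2003), 291–308.

[BCGGM1] M. Bainbridge, D. Chen, Q. Gendron, S. Grushevsky, M. Möller, *Strata of $k$-differentials*, Algebr. Geom. 6 (2019); arXiv:1610.09238.

[BCGGM2] M. Bainbridge, D. Chen, Q. Gendron, S. Grushevsky, M. Möller, *The moduli space of multi-scale differentials*, arXiv:1910.13492.

[B] C. Boissy, *Ends of strata of the moduli space of quadratic differentials*, Geom. Dedicata 159 (2012).

[BG] C. Boissy, S. Geninska, *Systoles in translation surfaces*, arXiv:1707.05060.

[CGP] M. Chan, S. Galatius, S. Payne, *Tropical curves, graph complexes, and top weight cohomology of $\mathcal M_g$*, J. Amer. Math. Soc. 34 (2021).

[C1] D. Chen, *Affine geometry of strata of differentials*, J. Inst. Math. Jussieu 18 (2019), 1331–1340.

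[C2] D. Chen, *Nonvarying, affine, and extremal geometry of strata of differentials*, arXiv:2209.05539.

[De] J.-P. Demailly, *Complex Analytic and Differential Geometry*, online book.

[Di] A. Dimca, *Sheaves in Topology*, Springer, 2004.

[DG] B. Dozier, S. Grushevsky, with an appendix by M. Lee, *Ends of the strata of differentials*, arXiv:2504.21756.

[EMM] A. Eskin, M. Mirzakhani, A. Mohammadi, *Isolation, equidistribution, and orbit closures for the $\mathrm{SL}(2,\mathbb R)$ action on moduli space*, Ann. of Math. 182 (2015).

[Hi] M. Hirsch, *Differential Topology*, Springer, 1976.

[KMS] S. Kerckhoff, H. Masur, J. Smillie, *Ergodicity of billiard flows and quadratic differentials*, Ann. of Math. 124 (1986).

[Mi] J. Milnor, *Morse Theory*, Princeton University Press, 1963.

[Mo] G. Mondello, *On the cohomological dimension of the moduli space of Riemann surfaces*, Duke Math. J. 166 (2017); arXiv:1405.2608.

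[Mu] S. Mullane, *Semipositivity and complete subvarieties of projectivised strata of holomorphic differentials*, arXiv:2610.41287.
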